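# Soliton resolution for generic non-integrable perturbations of the focusing nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider smooth, gauge invariant Hamiltonian perturbations of the focusing cubic nonlinear Schrödinger (NLS) equation on the line. We treat translation invariant perturbations of the equation with two or more components, and spatially periodic perturbations of the scalar equation. For a Baire generic perturbation we prove that every $H^1$ solution resolves, as $t\to\infty$ outside a set of times of density zero, into decoupled solitons and a remainder which tends to zero uniformly. Neither the perturbation nor the data need be small, and the data are subject to no decay, symmetry or spectral condition. Scattering theory is applied only where the solution is small.

## 1. Introduction

This paper concerns the large time behavior of solutions $\psi:\mathbb R\times\mathbb R\to\mathbb C^n$ of
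$$
i\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi+\partial_{\bar u}G(x,\psi)=0,\qquad \psi(\cdot,0)=\psi_0\in H^1(\mathbb R;\mathbb C^n),\tag{1.1}
$$
where $G(x,u)$ is real and $G(x,e^{i\theta}u)=G(x,u)$. We work in either of two settings.

**(H)** $n\ge2$ and $G$ is independent of $x$. The equation then keeps the phase, translation and Galilean symmetries of NLS.

**(P)** $n=1$ and $G$ has period one in $x$.

For $G=0$ these are the integrable equations of Manakov [15] and of Zakharov and Shabat [25]. For the scalar equation, Borghese, Jenkins and McLaughlin [3] proved that generic data in $H^{1,1}$ evolve into a multi-soliton and a radiative term of size $t^{-1/2}$. They pointed to non-integrable perturbations as a further goal. The soliton resolution conjecture [21] predicts that the splitting into solitons and radiation does not depend on integrability.

Much less is known when $G\ne0$. Deift and Zhou [6] treated small perturbations of the defocusing equation, which has no solitons. For the focusing equation there are asymptotic stability theorems near a soliton, such as [16]. For large data in high dimensions, Tao [23] constructed an attractor, without identifying its elements as solitons. Chatterjee [5] proved a statistical form of the conjecture for a discretized equation. Large data resolution is known for some equations with special structure, among them the Benjamin–Ono equation [10], the equivariant self-dual Chern–Simons–Schrödinger equation [13] and, along a sequence of times, the energy critical wave equation [8]. Komech has conjectured global attraction to solitary waves for *generic* equations with a given symmetry group; see [14].

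The main difficulty for (1.1) is to exclude localized solutions which oscillate forever without radiating. We do this for generic $G$. We know of no earlier large data resolution theorem, allowing any number of solitons, for a non-integrable semilinear Schrödinger equation.

### 1.1. Main results and remarks

For $3\le m\le\infty$ let $\mathcal G^m$ be the space of functions $G$ as in (H), respectively (P), whose derivatives of order at most $m$ are bounded, uniformly continuous, and zero on $\{u=0\}$. With the topology of uniform convergence of these derivatives it is a complete metric space. For $G\in\mathcal G^m$, conservation of mass and energy shows that every solution of (1.1) is global, and that $\sup_t\|\psi(t)\|_{H^1}$ is bounded in terms of $G$ and $\|\psi_0\|_{H^1}$ [4].

A *soliton* is a nonzero solution of (1.1) of the form
$$
e^{i\omega t}Q(x-ct),\qquad Q\in H^1,\quad \omega,c\in\mathbb R,
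$$
where $c=0$ in setting (P). We call $Q$ a soliton profile. We say that $u\in H^1$ is *$\epsilon$-resolved* if $u=Q_1+\dots+Q_J+q$, with $J\ge0$ soliton profiles $Q_j$, and
$$
\|q\|_{L^\infty}+\sum_{j\ne l}\int\big(|Q_j||Q_l|+|Q_j'||Q_l'|\big)dx+\Big|\,\|u\|_{H^1}^2-\sum_j\|Q_j\|_{H^1}^2-\|q\|_{H^1}^2\Big|<\epsilon.\tag{1.2}
$$

**Theorem 1.1.** *In either setting, and for each $3\le m\le\infty$, the following holds for all $G$ in a dense $G_\delta$ subset of $\mathcal G^m$. Given $M_0,\epsilon>0$ there is $T_0$ such that, for every solution of (1.1) with $\|\psi_0\|_{H^1}\le M_0$ and every bounded interval $I$ of length at least $T_0$,*
$$
\big|\{t\in I:\ \psi(t)\text{ is not $\epsilon$-resolved}\}\big|\le\epsilon|I|.
$$
*In particular, for every $\psi_0\in H^1$ there is a set $\mathcal T\subset\mathbb R_+$ of density one such that*
$$
\psi(x,t)=\sum_{j=1}^{J(t)}Q_j^t(x)+o_{L^\infty}(1),\qquad t\to\infty,\ t\in\mathcal T,
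$$
*where the $Q_j^t$ are soliton profiles and the left side of (1.2) tends to zero.*

**Remark 1.1.** Some genericity is necessary, and the exceptional set is dense. The integrable equation has time periodic two-soliton bound states of arbitrarily small amplitude [19]. They solve (1.1) whenever $G$ vanishes near $u=0$, and such $G$ are dense in $\mathcal G^m$. By the theorem, a generic perturbation destroys all bound states of this kind. In setting (P) it also destroys all travelling waves.

**Remark 1.2.** The case $m=\infty$ contains arbitrarily small smooth perturbations which leave the Taylor series of the nonlinearity unchanged. In the case $m=3$ the cubic term has no special role. Indeed, any $C^3$ potential which has the stated symmetries and is $o(|u|^2)$ agrees, on a given ball, with $\frac12|u|^4+G$ for some $G\in\mathcal G^3$.

**Remark 1.3.** The theorem falls short of the strongest form of the conjecture. We do not remove the exceptional times, prove convergence of the soliton parameters, or compute the profile of the radiation. The proof does not decide whether a prescribed $G$ is generic. It also leaves open the scalar equation with $G$ independent of $x$, for which Proposition 5.2 is vacuous.

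The proof studies limits of time averages of a solution, first for $G$ vanishing near $u=0$. The tails of such a limit solve the integrable equation. We show that they carry no high frequency radiation, with bounds independent of $G$. On the other hand, if the limit changes its shape, then a very small and very narrow bump added to $G$ forces it to emit such radiation. Baire's theorem turns this conflict into rigidity.

Several ideas have precedents. Reduction to a rigidity theorem for non-radiating solutions is the strategy of [8, 14, 17]. The destruction of periodic solutions by radiation is studied in [2, 7, 20, 22]. Proposition 4.1 is in the spirit of the reflectionless property of limit points in [18]. We also use the mass transport principle [1] and Fort's argument on semicontinuous maps [9].

### Organization of the rest of the paper

Section 2 collects the scattering theory we need. Section 3 introduces the limits of time averages, and Section 4 shows that their tails are smooth. Section 5 contains the perturbation argument. Section 6 identifies the limits as solitons, and Section 7 proves Theorem 1.1. Two estimates are proved in the appendices.

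## 2. Results of scattering theory for the unperturbed equation

For $r>0$ let
$$
\mathcal G_r=\{G\in\mathcal G^\infty:\ G(x,u)=0\text{ for }|u|\le r\}.
$$
This is a closed subspace of $\mathcal G^\infty$. Cutting off near $u=0$ and mollifying shows that $\bigcup_{r\le r_0}\mathcal G_r$ is dense in $\mathcal G^m$, for every $r_0>0$ and every $m$.

Equation (1.1) with $G=0$ is the compatibility condition for
$$
\chi_x=\mathcal L\chi,\qquad \chi_t=(z\mathcal L+\mathcal C)\chi,\tag{2.1}
$$
where $z=\xi+i\eta$ and
$$
\mathcal L=-iz(\Lambda+1)+\Psi,\quad \mathcal C=-\tfrac i2\Lambda(\Psi^2-\Psi_x),\quad
\Lambda=\begin{pmatrix}I_n&0\\0&-1\end{pmatrix},\quad \Psi=\begin{pmatrix}0&\psi\\-\psi^*&0\end{pmatrix}.
$$
Here $^*$ denotes the conjugate transpose. Both $\Psi$ and $\mathcal C$ are skew-Hermitian. With $\chi=(\chi_1,\chi_2)\in\mathbb C^n\times\mathbb C$, the first equation reads
$$
\chi_1'=-2iz\chi_1+\psi\chi_2,\qquad \chi_2'=-\psi^*\chi_1.\tag{2.2}
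$$
For $\eta>0$ the *Jost solution* $\chi(x,t;z)$ is the solution of (2.2) which tends to $\mathbf e=(0,1)$ as $x\to+\infty$. It is defined by
$$
\chi_1(x)=-\int_x^\infty e^{2iz(y-x)}\psi\chi_2\,dy,\qquad \chi_2(x)=1+\int_x^\infty\psi^*\chi_1\,dy .
$$
We use three standard facts.

- Eliminating $\chi_1$ gives a Volterra equation whose kernel has a majorant of integral at most $\|\psi\|^2_{L^2(x,\infty)}/2\eta$. Hence $\chi$ is holomorphic in $\mathbb C^+$, depends smoothly on $\psi\in L^2$, and satisfies
$$
|\chi_2(x)-1|\le\exp\big(\|\psi\|^2_{L^2(x,\infty)}/2\eta\big)-1.\tag{2.3}
$$
- Every solution of (2.2) has $(|\chi|^2)'=4\eta|\chi_1|^2$. So the Jost solution satisfies $|\chi|\le1$, and a solution which tends to zero at $+\infty$ is zero.
- Suppose $\psi\in C^1_tH^\sigma_x$ for all $\sigma$, and $\psi$ solves the unperturbed equation in a region $x\ge X(t)$. Then the Jost solution satisfies both equations (2.1) there. Indeed, $\chi_t-(z\mathcal L+\mathcal C)\chi$ solves (2.2) and tends to zero at $+\infty$.

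**Lemma 2.1.** *Let $\psi$ solve (1.1) with $G\in\mathcal G_r$. Let $v>0$, $t_1\neq t_0$ and $X(t)=x_0+v|t-t_0|$. Assume that $|\psi(x,t)|\le r/2$ for $x\ge X(t)$ and $t$ between $t_0$ and $t_1$. Then there is an entire matrix function $U(z)$, unitary for real $z$, such that*
$$
\chi(x_0,t_0;z)=U(z)\chi(X(t_1),t_1;z),\qquad z\in\mathbb C^+.\tag{2.4}
$$
*If $\eta\le0$, $|\xi|\ge v$ and $\xi(t_1-t_0)<0$, then*
$$
\log|U(z)\mathbf e|\le\frac{|\eta|}{2|\xi|}\Big|\int_{t_0}^{t_1}|\psi(X(t),t)|^2dt\Big|.\tag{2.5}
$$

*Proof.* Suppose first that $\psi(t_0)\in H^\infty$, and assume only $|\psi|\le r$ in the region. Put $c=v\operatorname{sgn}(t_1-t_0)$. Let $U$ be the propagator from $t_1$ to $t_0$ of
$$
\dot Y=\big((z+c)\mathcal L+\mathcal C\big)Y
$$
along $x=X(t)$. Then (2.4) holds. The Hermitian part of the generator is $\eta(2\xi+c)(\Lambda+1)+i\eta\Psi$. Thus $U$ is unitary for real $z$, and it is bounded on compact sets in terms of $r$, $v$ and $|t_1-t_0|$ only.

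Let $t_1>t_0$, $\eta\le0$ and $\xi\le-v$. With $a=|Y_1|/|Y|$,
$$
\frac d{dt}\log|Y|\ge2|\eta|\big(|\xi|a^2-|\psi|a\big)\ge-\frac{|\eta||\psi|^2}{2|\xi|}.
$$
This gives (2.5). The case $t_1<t_0$ is the same with $t$ reversed.

In general, approximate $\psi$ in $C_tH^1_x$, between $t_0$ and $t_1$, by $H^\infty$ solutions of (1.1). They are eventually bounded by $r$ in the region. By Montel's theorem a subsequence of their propagators converges, and the limit has the stated properties. ∎

The next lemma is proved in Appendix A. Put
$$
\mathcal D_R=\{z:\ |\xi|>R,\ |\eta|<|\xi|\}.
$$

**Lemma 2.2.** *Let $R\ge1$ and $\|\psi\|_{H^1(-2,2)}\le R$. Suppose that (2.2) has a solution on $(-2,2)$ which is holomorphic in $z\in\mathcal D_R$, with $|\chi|\le e^R$, and with $|\chi|=1$ for real $z$. Then $\|\psi\|_{H^\sigma(-1,1)}\le C(\sigma,R,n)$ for every $\sigma$.*

## 3. Time averages

Let $\mathcal X=C(\mathbb R^2;\mathbb C^n)$, with the metric
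$$
d(\psi,\phi)=\sum_{j\ge1}2^{-j}\min\Big(1,\max_{|x|,|t|\le j}|\psi-\phi|\Big).
$$
Let $\mathcal S_M(G)\subset\mathcal X$ be the set of solutions of (1.1) with $\sup_t\|\psi(t)\|_{H^1}\le M$. They are bounded by $M$, and $\psi_t$ is bounded in $H^{-1}$, so they are uniformly Hölder continuous. Distributional solutions in $L^\infty_tH^1_x$ are unique, by Gronwall's inequality in $L^2$. Consequently:

**(C)** *If $G_j\to G$ in $\mathcal G^3$ and $\psi_j\in\mathcal S_M(G_j)$, then a subsequence converges in $\mathcal X$ to an element of $\mathcal S_M(G)$.*

For $\mathbf a=(y,j)\in\mathbb Z^2$ put $\mathsf T_{\mathbf a}\psi=\psi(\cdot+y,\cdot+j)$. Define
$$
\mathcal E(\psi)=\int_0^1\max_{0\le x\le1}|\psi(x,t)|^2dt .
$$
By the Sobolev inequality, $\sum_y\mathcal E(\mathsf T_{y,j}\psi)\le2M^2$ on $\mathcal S_M(G)$.

An *$M$-ensemble* for $G$ is a Borel measure $\nu$ on $\mathcal S_M(G)\setminus\{0\}$ which is invariant under all $\mathsf T_{\mathbf a}$ and satisfies $\int\mathcal E\,d\nu\le2M^2$. It may be zero or have infinite total mass.

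**Lemma 3.1.** *In each of the following cases, a subsequence of $\nu_j$ converges to an $M$-ensemble for $G$, when tested against continuous functions vanishing near $0$.*

*a. $G_j\to G$ in $\mathcal G^3$, and $\nu_j$ is an $M$-ensemble for $G_j$.*

*b. $\psi_j\in\mathcal S_M(G)\setminus\{0\}$, the integers $T_j$ tend to infinity, and*
$$
\nu_j=\frac1{T_j}\sum_{l=0}^{T_j-1}\sum_{y\in\mathbb Z}\delta_{\mathsf T_{y,l}\psi_j}.
$$

*Proof.* By (C), the measures live on $\mathcal K\setminus\{0\}$ for a compact invariant set $\mathcal K$. Every $\phi\in C_c(\mathcal K\setminus\{0\})$ is dominated by a multiple of a finite sum of the functions $\mathcal E\circ\mathsf T_{\mathbf a}$. Hence the $\nu_j$ are locally uniformly finite and have a vague limit point $\nu$. It is carried by $\mathcal S_M(G)$, by (C), and the bound on $\int\mathcal E\,d\nu$ passes to the limit. Invariance is clear in case a. In case b, a unit time shift changes $\int\phi\,d\nu_j$ by $O(1/T_j)$. ∎

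**Proposition 3.2.** *Let $\nu$ be an $M$-ensemble and $r>0$. For $\nu$-almost every $\psi$ there is an integer $v\ge1$ with the following properties.*

*a. $|\psi(x,t)|\le r/2$ for $|x|\ge v(1+|t|)$.*

*b. For every $\ell>0$, $\displaystyle\int_{\mathbb R}\max_{||x|-v|t||\le\ell}|\psi(x,t)|^2dt<\infty$.*

*c. $\displaystyle\liminf\int_{|x|\ge v|t|}|\psi(x,t)|^2dx=0$, both as $t\to+\infty$ and as $t\to-\infty$.*

*Proof.* Gauge invariance gives $\partial_t|\psi|^2+\partial_x\operatorname{Im}(\psi^*\psi_x)=0$. Hence, for $0\le b<b'$,
$$
\int_{|x|\ge b'}|\psi(t)|^2\le\int_{|x|\ge b}|\psi(0)|^2+\frac{M^2|t|}{b'-b}.\tag{3.1}
$$
Take $b=v/2$ and $b'=v(1+|t|)$. The right side tends to zero as $v\to\infty$, uniformly in $t$. With the $H^1$ bound this proves a for all large $v$.

Let $E_k$ be the set of $\psi$ whose mass is at least $1/k$, with nine tenths or more of it in $[-k,k]$ at time zero. These sets exhaust the nonzero solutions. By (3.1), for $\psi\in E_k$ at least four fifths of the mass at time $t$ lies in $|x|\le k+10kM^2|t|$. It follows that, for any $\psi$, any two points of the set
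$$
\mathcal Y(\psi)=\{\mathbf a\in\mathbb Z^2:\ \mathsf T_{-\mathbf a}\psi\in E_k\}
$$
satisfy
$$
|y-y'|\le2k+10kM^2|j-j'|.\tag{3.2}
$$
By invariance of $\nu$, for every $A\subset\mathbb Z^2$,
$$
\int_{E_k}\sum_{\mathbf a\in A}\mathcal E(\mathsf T_{\mathbf a}\psi)\,d\nu=\int\#\big(A\cap\mathcal Y(\psi)\big)\,\mathcal E(\psi)\,d\nu.\tag{3.3}
$$

Fix an integer $v>10kM^2$. First let $A$ index the unit squares which meet $\{||x|-v|t||\le\ell\}$. By (3.2), the cardinality in (3.3) is bounded independently of $\psi$. So (3.3) is finite, and b holds almost everywhere on $E_k$.

Next let $A$ index the squares in row $j$ which meet $\{|x|\ge v|t|\}$. The cardinality is at most $2k+1$, and for each $\psi$ it is zero when $|j|$ is large. So (3.3) tends to zero as $j\to\pm\infty$, and Fatou's lemma gives c almost everywhere on $E_k$. Discarding the null sets for all integers $k,v,\ell$ completes the proof. ∎

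We call a solution with properties a–c *confined*. By invariance, almost every $\psi$ has all its translates $\mathsf T_{\mathbf a}\psi$ confined.

## 4. Extending the Jost solution across the real axis

Throughout Sections 4–6 we fix $r>0$. For an integer $L\ge2$ let
$$
\mathcal W_L=\{(x,t):\ ||x|-L|<1,\ |t|<2\}.
$$

**Proposition 4.1.** *There are constants $C_\gamma(R)$, depending only on $\gamma\in\mathbb N^2$, $R$ and $n$, with the following property. Let $G\in\mathcal G_r$ and let $\psi$ be a confined solution. Then for every large integer $L$ there is an integer $R$ such that $\psi$ solves Problem 4.1.*

**Problem 4.1.** *Find a function $\psi$ with the following properties.*

1. *$\psi\in\mathcal S_R(G)$.*
2. *$|\psi|\le r$ on $\mathcal W_L$.*
3. *$\psi$ is smooth on $\mathcal W_L$, and $|\partial^\gamma\psi|\le C_\gamma(R)$ there for all $\gamma$.*

We denote the set of solutions by $\mathcal B_{L,R}(G)$. Conditions 2 and 3 are closed in $\mathcal X$ and do not involve $G$. Hence (C) also holds for these sets.

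*Proof of Proposition 4.1.* We treat the right half of $\mathcal W_L$. The left half follows by reflection. Let $L\ge3v+2$. For $|x_0-L|<2$ and $|t_0|<2$, the path $X(t)=x_0+v|t-t_0|$ lies in $x\ge v(1+|t|)$. By Proposition 3.2b we can choose an integer $R\ge v$ such that $\psi\in\mathcal S_R(G)$ and
$$
\int_{\mathbb R}|\psi(X(t),t)|^2dt\le R
$$
for all these paths.

Fix $(x_0,t_0)$, and take $t_j\to+\infty$ as in Proposition 3.2c. Write $\chi^j(z)=\chi(X(t_j),t_j;z)$. By (2.3), $\chi^j_2(i)\to1$. Since $|\chi^j|\le1$, Poisson's formula gives, for the boundary values,
$$
\frac1\pi\int_{\mathbb R}\frac{|\chi^j(\xi)-\mathbf e|^2}{1+\xi^2}\,d\xi\le2\big(1-\operatorname{Re}\chi_2^j(i)\big)\longrightarrow0.\tag{4.1}
$$
Let $U_j$ be given by Lemma 2.1. On the left component of $\mathcal D_R$ define
$$
Y_j(z)=\begin{cases}\chi(x_0,t_0;z),&\eta>0,\\ U_j(z)\mathbf e,&\eta<0.\end{cases}
$$
By (2.5), $|Y_j|\le e^R$. The distribution $\bar\partial Y_j$ is supported on the real axis, where its density is a constant multiple of the jump $U_j(\chi^j-\mathbf e)$. By unitarity and (4.1), the jump tends to zero in $L^2_{\rm loc}$.

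Any weak-$*$ limit of $Y_j$ is therefore holomorphic. It extends $\chi(x_0,t_0;\cdot)$ and is bounded by $e^R$. On the real axis it has norm one, because there it is the $L^2_{\rm loc}$ limit of the unit vectors $U_j\mathbf e$. Taking $t_j\to-\infty$ gives the same extension to the right component of $\mathcal D_R$.

By analytic continuation, the extension solves (2.2) as a function of $x_0\in(L-2,L+2)$. Lemma 2.2 bounds all $x$-derivatives of $\psi$ on $\mathcal W_L$ in terms of $R$. The unperturbed equation, which holds there, bounds the remaining derivatives. ∎

## 5. Analysis of the interior problem

We now study solutions of Problem 4.1 on $|x|\le L$, regarding $x$ as the evolution variable.

### 5.1. Regularity and the absence of emission

Write
$$
\|\psi\|_{\sigma,a}=\sup_{|x|\le L}\|\psi(x,\cdot)\|_{H^\sigma(-a,a)}.
$$
For smooth $f$ with $f(x,0)=0$, put
$$
[f]_\sigma=1+\sup_x\|f(x,\cdot)\|_{C^{\lceil\sigma\rceil+1}(|u|\le R+1)}.
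$$
We use Moser's inequality [24]: if $\sigma\ge0$ and $|w|\le R$, then
$$
\|f(x,w)\|_{H^\sigma(\mathbb R)}\le C_{\sigma,R}[f]_\sigma\|w\|_{H^\sigma(\mathbb R)}.
$$

**Lemma 5.1.** *Let $\psi\in\mathcal B_{L,R}(G)$. Write its equation in any way as*
$$
i\psi_t+\tfrac12\psi_{xx}+f(x,\psi)+h(x,t)=0 .
$$
*Let $\sigma\ge0$ and $0<a<b<2$, and let $\varphi\in C_c^\infty(-b,b)$ equal one on $[-a,a]$. Then*
$$
\|\psi\|_{\sigma+\frac12,a}\le C\Big(1+[f]_\sigma\|\psi\|_{\sigma,b}+\int_{-L}^L\|h(x,\cdot)\|_{H^\sigma(-b,b)}dx\Big).\tag{5.1}
$$
*Moreover, the function*
$$
H(\tau)=\int_{-L}^L\int_{\mathbb R}e^{-i\sqrt{2|\tau|}\,x-i\tau t}\varphi(t)h(x,t)\,dt\,dx,\qquad\tau<0,
$$
*satisfies*
$$
\big\||\tau|^\sigma H\big\|_{L^2(\tau<0)}\le C\big(1+[f]_\sigma\|\psi\|_{\sigma,b}\big).\tag{5.2}
$$
*The constants do not depend on $G$, $f$, $h$ or $\psi$.*

*Proof.* Put $w=\varphi\psi$ and $g=i\varphi'\psi-\varphi f(x,\psi)-\varphi h$. After a Fourier transform in $t$,
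$$
\hat w_{xx}-\kappa^2\hat w=2\hat g,\qquad \kappa=\begin{cases}\sqrt{2\tau},&\tau\ge0,\\ i\sqrt{2|\tau|},&\tau<0.\end{cases}
$$
Thus $y_\pm=\hat w_x\pm\kappa\hat w$ satisfy
$$
\partial_x(e^{\mp\kappa x}y_\pm)=2e^{\mp\kappa x}\hat g.\tag{5.3}
$$
By condition 3 of Problem 4.1, $\hat w$ and $\hat w_x$ are uniformly $O(\langle\tau\rangle^{-\infty})$ at $x=\pm L$.

Integrate (5.3) from $x=L$ for $y_+$, and from $x=-L$ for $y_-$. As $\operatorname{Re}\kappa\ge0$, this bounds $\hat w_x$ and $\kappa\hat w$. For $|\tau|\le1$ we recover $\hat w$ by integrating $\hat w_x$. The result is
$$
\langle\tau\rangle^{1/2}|\hat w(x,\tau)|\le C\int_{-L}^L|\hat g(x',\tau)|\,dx'+O(\langle\tau\rangle^{-\infty}).
$$
The inequalities of Minkowski and Moser now give (5.1).

For $\tau<0$, integrating (5.3) over $[-L,L]$ gives $\int_{-L}^Le^{-\kappa x}\hat g\,dx=O(\langle\tau\rangle^{-\infty})$. The term $-\varphi h$ contributes $-H$ to this integral. Estimating the other two terms as before gives (5.2). ∎

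Iterating (5.1) with $h=0$, and then using the equation, shows that every $\psi\in\mathcal B_{L,R}(G)$ is smooth on $[-L,L]\times(-2,2)$. Its $C^2$ norm on
$$
\mathcal R=[-L,L]\times[-\tfrac32,\tfrac32]
$$
is bounded in terms of $L$, $R$ and finitely many derivatives of $G$.

### 5.2. Generic perturbations

The gauge invariant functions of $(x,u)$ which we may add to $G$ are expressed through the map
$$
s(x,u)=uu^*\quad\text{in (H)},\qquad s(x,u)=(e^{2\pi ix},|u|^2)\quad\text{in (P)}.
$$
It takes values in a real Euclidean space. We write $s_\psi(x,t)=s(x,\psi(x,t))$.

**Proposition 5.2.** *For all $G$ in a residual subset of $\mathcal G_r$, all integers $L,R$ and all $\psi\in\mathcal B_{L,R}(G)$, the differential of $s_\psi$ has rank at most one at every point of $(-L,L)\times(-1,1)$ where $|\psi|>r$.*

*Proof.* **Step 1: the residual set.** Let $\mathcal O$ range over the closed balls of $\mathcal X$ with rational radii and centers in a countable dense set. By (C), each set
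$$
\{G\in\mathcal G_r:\ \mathcal B_{L,R}(G)\cap\mathcal O\ne\emptyset\}
$$
is closed, so its boundary is nowhere dense. Let $G$ lie outside all of these countably many boundaries, and let $\psi\in\mathcal B_{L,R}(G)$. Then each ball $\mathcal O$ containing $\psi$ meets $\mathcal B_{L,R}(G')$ for all $G'$ near $G$. Interpolating with the uniform $C^2$ bound, we obtain:

**(S)** *For each $\delta>0$, every $G'\in\mathcal G_r$ close enough to $G$ has a solution $\psi'\in\mathcal B_{L,R}(G')$ with $\|\psi'-\psi\|_{C^1(\mathcal R)}<\delta$.*

Suppose that $ds_\psi$ has rank two at a point as in the statement. We will contradict (S).

**Step 2: the perturbation.** The image under $s_\psi$ of any neighborhood of that point has positive two-dimensional Hausdorff measure. By the area formula, the image of the points of $\mathcal R$ where the rank is less than two has measure zero. So there is a value $s_0$, corresponding to $|u|>r$ and attained at some $|t|<1$, all of whose preimages in $\mathcal R$ are points of rank two.

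These preimages are isolated, hence finite in number, and none has $|x|=L$. Choose $1<a<b<\frac32$ so that none has $a\le|t|\le b$. Call those with $|t|<a$ $p_1,\dots,p_J$, so that $J\ge1$.

Choose an affine map $\Phi$ into $\mathbb R^2$ such that $\Phi(s_0)=0$ and $d(\Phi\circ s_\psi)$ is invertible at each $p_j$. Take small disjoint discs $D_j\subset(-L,L)\times(-a,a)$, centered at $p_j$, on which this differential is nearly constant. On the rest of $[-L,L]\times[-b,b]$ we have $|s_\psi-s_0|\ge3d_0$ for some $d_0>0$. Decrease $d_0$ so that $|s(x,u)-s_0|\le2d_0$ implies $|u|>r$. Let $\zeta$ be a smooth cutoff, equal to one for $|s-s_0|\le d_0$ and to zero for $|s-s_0|\ge2d_0$.

Fix $\delta$ so small that every $\psi'$ within $\delta$ of $\psi$ in $C^1(\mathcal R)$ has the following properties on $[-L,L]\times[-b,b]$.

- The function $\zeta(s_{\psi'})$ vanishes outside the discs.
- On $D_j$ the map $\Phi\circ s_{\psi'}$ is bi-Lipschitz, with uniform constants.
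- This map has a zero in the concentric disc of half the radius, and $|s_{\psi'}-s_0|<d_0/2$ at that zero.

Fix $B\in C_c^\infty(\mathbb R^2;\mathbb R)$ with $\int B\ne0$, and put
$$
G_\lambda=\lambda^{-K-1}\zeta(s)B(\lambda\Phi(s))\in\mathcal G_r .
$$
Then $\|G_\lambda\|_{C^j}\le C_j\lambda^{j-K-1}$. Fix an integer $K\ge30$ so large that (S) applies to $G+G_\lambda$ for all large $\lambda$. Let $\psi_\lambda\in\mathcal B_{L,R}(G+G_\lambda)$ be the solutions it provides. Set
$$
f=|u|^2u+\partial_{\bar u}G,\qquad h_\lambda(x,t)=\partial_{\bar u}G_\lambda(x,\psi_\lambda(x,t)).
$$
On $[-L,L]\times[-b,b]$, the function $h_\lambda$ is supported within distance $C/\lambda$ of the zeros $p_j^\lambda=(x_j^\lambda,t_j^\lambda)\in D_j$ of $\Phi\circ s_{\psi_\lambda}$. From now on constants are independent of $\lambda$.

**Step 3: an upper bound for the emission.** First apply (5.1) with nonlinearity $f+\partial_{\bar u}G_\lambda$ and $h=0$, on a decreasing sequence of time intervals containing $[-b,b]$. The steps $\sigma=0,\frac12,\dots,K-1$ have bounded constants. Each of the seven steps $\sigma=K-\frac12,\dots,K+\frac52$ costs at most a factor $C\lambda^4$. By Sobolev embedding, on $|t|\le b$ we get $|\partial_t^j\psi_\lambda|\le C$ for $j\le K-2$, and $|\partial_t^j\psi_\lambda|\le C\lambda^{28}$ for $j\le K+2$. Since $K\ge30$,
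$$
|\partial_t^j\psi_\lambda|\le C\lambda^{j-1},\qquad 1\le j\le K+2 .
$$
The chain rule now gives $|\partial_t^jh_\lambda|\le C\lambda^{j-K}$ for $j\le K+2$. Using the size of the support and interpolating,
$$
\int_{-L}^L\|h_\lambda(x,\cdot)\|_{H^\sigma(-b,b)}dx\le C\lambda^{\sigma-K-3/2},\qquad0\le\sigma\le K+2.
$$
The right side is bounded for $\sigma\le K+\frac32$.

Now apply (5.1) again, with the fixed nonlinearity $f$ and $h=h_\lambda$, for $\sigma=0,\frac12,\dots,K+\frac32$. We obtain $\|\psi_\lambda\|_{K+2,b'}\le C$ for some $b'\in(a,b)$. Let $H_\lambda$ be the function of Lemma 5.1 formed with $h_\lambda$ and the intervals $(-a,a)\subset(-b',b')$. By (5.2) with $\sigma=K+2$,
$$
\int_{-2}^{-1}\big|\lambda^{K+2}H_\lambda(\lambda\tau)\big|^2d\tau\le C/\lambda.\tag{5.4}
$$

**Step 4: a lower bound.** Pass to a sequence $\lambda\to\infty$ along which the points $p_j^\lambda$ converge and $\psi_\lambda$ converges in $C^1(\mathcal R)$. Let $A_j$ be the limit of $d(\Phi\circ s_{\psi_\lambda})(p^\lambda_j)$. It is invertible. Let $\ell_j$ be the second row of $A_j^{-1}$, and let $V_j\in\mathbb C^n$ be the limit of $\partial_{\bar u}(\ell_j\cdot\Phi\circ s)$ at $(x_j^\lambda,\psi_\lambda(p_j^\lambda))$.

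The time derivative of $\ell_j\cdot\Phi\circ s_{\psi_\lambda}$ at $p_j^\lambda$ tends to one. Since $s$ has no explicit dependence on $t$, it follows that $V_j\ne0$.

Near $p_j^\lambda$ we have $\zeta=1$, and so
$$
h_\lambda=\lambda^{-K}\sum_{l=1,2}(\partial_lB)(\lambda\Phi\circ s_{\psi_\lambda})\,\partial_{\bar u}(\Phi_l\circ s).
$$
Substitute $(x,t)=p_j^\lambda+p/\lambda$ in the definition of $H_\lambda$. On the support, $\sqrt{2\lambda|\tau|}\,(x-x_j^\lambda)=O(\lambda^{-1/2})$. Also
$$
\int_{\mathbb R^2}(\nabla B)(A_jp)e^{-i\tau p_2}dp=\frac{i\tau\hat B(\tau\ell_j)}{|\det A_j|}\,\ell_j .
$$
Therefore, uniformly for $\tau\in[-2,-1]$,
$$
\lambda^{K+2}H_\lambda(\lambda\tau)=\sum_{j=1}^Je^{-i\sqrt{2\lambda|\tau|}\,x_j^\lambda-i\lambda\tau t_j^\lambda}\,b_j(\tau)+o(1),\qquad b_j(\tau)=\frac{i\tau\hat B(\tau\ell_j)}{|\det A_j|}V_j.
$$
Each $b_j$ is analytic and not identically zero.

The terms of this sum are asymptotically orthogonal in $L^2(-2,-1)$. To see this, take $j\ne l$. If $t_j^\lambda-t_l^\lambda$ has a nonzero limit, the difference of the phases has a monotone derivative of size comparable to $\lambda$. Otherwise $x_j^\lambda-x_l^\lambda$ has a nonzero limit, and the second derivative has size comparable to $\lambda^{1/2}$. Van der Corput's lemma applies in both cases.

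The left side of (5.4) thus tends to $\sum_j\|b_j\|^2_{L^2(-2,-1)}>0$, a contradiction. ∎

## 6. Identifying the solitons

Write $P=i\partial_t+\frac12\partial_x^2$. We need the following known unique continuation property (see [12]). A proof is included in Appendix B.

**Lemma 6.1.** *Let $V$ be smooth on $\mathbb R^2$ with $|PV|\le C|V|$. If $V$ vanishes near $(x_0,t_0)$, then $V(\cdot,t_0)=0$.*

**Proposition 6.2.** *For all $G$ in a residual subset of $\mathcal G_r$, every $M$ and every $M$-ensemble $\nu$ for $G$, almost every $\psi$ is a soliton or satisfies $\sup|\psi|\le r$.*

*Proof.* Let $G$ be as in Proposition 5.2. Apply Propositions 3.2, 4.1 and 5.2 to all integer translates. We find that almost every $\psi$ is confined and smooth on $\mathbb R^2$, and that $ds_\psi$ has rank at most one on $\Omega=\{|\psi|>r\}$. Assume that $\Omega\ne\emptyset$, and put $\rho=|\psi|^2$.

**Setting (P).** The rank condition says that $\rho_t=0$ on $\Omega$. Hence each component of $\Omega$ has the form $I\times\mathbb R$, with $I$ a bounded interval and $\rho=r^2$ at its endpoints. Write $\psi=\sqrt\rho\,e^{i\vartheta}$ there. The equation becomes
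$$
\rho\vartheta_x=j(t),\qquad\vartheta_t+\tfrac12\vartheta_x^2=b(x)
$$
for some functions $j$ and $b$. Cross differentiation gives
$$
j'/\rho-j^2\rho'/\rho^3=b'(x).
$$
Evaluating at a maximum of $\rho$ shows that $j'$ is constant. Evaluating at a point with $\rho'\ne0$ then shows that $j^2$ is constant. So $j$ is constant, and $\vartheta_t$ equals a constant $\omega$.

The function $V=\psi_t-i\omega\psi$ solves the linearized equation and vanishes on $I\times\mathbb R$. By Lemma 6.1 it vanishes identically, so $\psi$ is a soliton.

**Setting (H).** For $\varrho>r$, the function $G(\varrho\,\cdot)$ on the unit sphere descends to $\mathbb{CP}^{n-1}$. We impose the further condition that, for all rational $r<\varrho_1<\varrho_2$, the two resulting functions have no common critical point. For each pair the condition is open. It is also dense: make the first function Morse, and then perturb the second at the finitely many critical points of the first. So we still have a residual set.

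*Step 1: the direction of $\psi$ varies.* The differential of $u\mapsto uu^*$ at $u\neq0$ has kernel $i\mathbb Ru$. Thus at points of $\Omega$ where $\partial_xs_\psi\ne0$, the rank condition reads
$$
Z\psi=0,\qquad Z=\partial_t+\beta\partial_x-i\alpha,\tag{6.1}
$$
with smooth real functions $\alpha,\beta$. Put
$$
w=|\psi|^2|\psi_x|^2-|\psi^*\psi_x|^2,\qquad\Omega'=\Omega\cap\{w>0\}.
$$
On $\Omega'$ the vectors $\psi,\psi_x$ are independent over $\mathbb C$, and (6.1) holds.

We claim that $\Omega'\ne\emptyset$. Otherwise, near a point of $\Omega$ with $\rho_x\ne0$, we have $\psi_x\in\mathbb C\psi$ and, by (6.1), $\psi_t\in\mathbb C\psi$. Then $\psi$ takes values in a fixed complex line there, and by the equation so does $\partial_{\bar u}G(\psi)$. This line is a critical point of $G(\varrho\,\cdot)$ for an interval of values of $\varrho$, which we have excluded.

*Step 2: the sign of $\beta_x$.* Let $f$ be the full nonlinearity. Gauge invariance gives
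$$
Z(f(\psi))=df(\psi)[Z\psi].\tag{6.2}
$$
So $ZP\psi=0$ on $\Omega'$, and hence $[P,Z]\psi=0$. Explicitly,
$$
\beta_x\psi_{xx}+\big(\tfrac12\beta_{xx}+i(\beta_t-\alpha_x)\big)\psi_x+\big(\alpha_t-\tfrac i2\alpha_{xx}\big)\psi=0.
$$
Write the orthogonal projection of $-\psi_{xx}$ onto the span of $\psi_x,\psi$ as $p\psi_x+q\psi$. The coefficients $p,q$ are smooth, and
$$
\tfrac12\beta_{xx}+i(\beta_t-\alpha_x)=p\beta_x,\qquad\alpha_t-\tfrac i2\alpha_{xx}=q\beta_x.\tag{6.3}
$$
It follows that
$$
\partial_x\beta_x=2(\operatorname{Re}p)\beta_x,\qquad
\partial_t\beta_x=\big(\operatorname{Im}p_x+2\operatorname{Re}p\operatorname{Im}p-2\operatorname{Im}q\big)\beta_x .
$$
So on each component of $\Omega'$, the function $\beta_x$ is everywhere positive, everywhere negative, or identically zero.

*Step 3: $\beta_x=0$ for almost every $\psi$.* Let $\Omega_t^-$ be the set of $x$ such that $(x,t)\in\Omega'$ and $\beta_x(x,t)<0$. Put
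$$
\mathcal V_t(\psi)=\int_{\Omega_t^-}w\,dx\le M^4 .
$$
For $x\in\Omega^-_{t_0}$ let $X(t;x)$ solve $\dot X=\beta(X,t)$ with $X(t_0;x)=x$. By (6.1), $\psi(X,t)$ and $\psi(x,t_0)$ differ by a phase. Differentiating this relation in $x$ gives
$$
w(X,t)X_x^2=w(x,t_0).
$$
By Step 2, $X_x=\exp\int_{t_0}^t\beta_x\,dt'<1$ for $t>t_0$. Thus $|\psi|$ is constant along the curve and $w$ increases. By Proposition 3.2a the curve is bounded on bounded time intervals. It therefore exists, and stays in $\Omega'$, for all $t>t_0$. Changing variables,
$$
\mathcal V_t\ge\int_{\Omega_{t_0}^-}\frac{w(x,t_0)}{X_x}\,dx\ge\mathcal V_{t_0},
$$
and the last inequality is strict unless $\Omega_{t_0}^-=\emptyset$.

The function $\mathcal V_t$ is measurable, since derivatives are limits of difference quotients. It is invariant under spatial shifts. Put
$$
\mu_j(\psi)=\int_j^{j+1}\!\!\int_0^1|\psi|^2dx\,dt .
$$
For every $j$, the sum $\sum_y\mu_j(\mathsf T_{y,0}\psi)$ is the mass $\|\psi\|_2^2$. Spatial invariance of $\nu$, followed by time invariance, gives
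$$
\int\mathcal V_j\mu_0\,d\nu=\sum_y\int\frac{\mathcal V_j\,\mu_0\,(\mu_j\circ\mathsf T_{y,0})}{\|\psi\|_2^2}\,d\nu=\int\mathcal V_j\mu_j\,d\nu=\int\mathcal V_0\mu_0\,d\nu<\infty .
$$
By monotonicity, $\mathcal V_j=\mathcal V_0$ for all $j\in\mathbb Z$ almost everywhere on $\{\mu_0>0\}$. By spatial invariance the same holds almost everywhere. So all the sets $\Omega_t^-$ are empty. The same argument backward in time excludes $\beta_x>0$.

*Step 4: conclusion.* On a disc in $\Omega'$, (6.3) now gives
$$
\alpha=\alpha_0+cx,\qquad\beta=\beta_0+ct
$$
with constants $\alpha_0,\beta_0,c$. Extend $Z$ to $\mathbb R^2$ by these formulas. Then $[P,Z]=0$, so by (6.2) the function $Z\psi$ solves the linearized equation. By Lemma 6.1 it vanishes on a horizontal strip. Integrating $Z\psi=0$ there gives
$$
\psi(x+X(t),t)=e^{icx(t-t_0)+i\vartheta(t)}\psi(x,t_0)
$$
for real functions $X,\vartheta$. Conservation of the momentum $\operatorname{Im}\int\psi^*\psi_x$ forces $c=0$. Hence $\psi=e^{i\alpha_0t}Q(x-\beta_0t)$ on the strip. This formula defines a solution for all $t$, which equals $\psi$ by uniqueness. ∎

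## 7. Long time asymptotics for the perturbed equation

Let $\mathrm{Sol}\subset\mathcal X$ be the set of $\psi$ for which the distributions $\psi_t,\psi_x,i\psi$ are linearly dependent over $\mathbb R$. In setting (P), omit $\psi_x$ from this list. The set $\mathrm{Sol}$ is closed and contains $0$. For a nonzero element of $\mathrm{Sol}\cap\mathcal S_M(G)$ the coefficient of $\psi_t$ cannot vanish, since $\psi(t)\in L^2$. Such an element is therefore a soliton.

Put $D(\psi)=\operatorname{dist}(\psi,\mathrm{Sol})$, so that $D(\psi)\le\sup|\psi|$. For $\delta>0$ define
$$
\Theta_{M,\delta}(G)=\sup\Big\{\int(D-\delta)_+\,d\nu:\ \nu\text{ is an $M$-ensemble for }G\Big\}.
$$
By Lemma 3.1a, $\Theta_{M,\delta}$ is upper semicontinuous on $\mathcal G^m$, so its zero set is a $G_\delta$. By Proposition 6.2 the zero set contains a dense subset of $\mathcal G_r$ for each $r\le\delta$. It is therefore dense in $\mathcal G^m$. By Baire's theorem,
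$$
\mathcal G_{\rm gen}=\bigcap_{M,k\ge1}\{\Theta_{M,1/k}=0\}
$$
is a dense $G_\delta$ in $\mathcal G^m$, where $M$ and $k$ run over the integers.

*Proof of Theorem 1.1.* Let $G\in\mathcal G_{\rm gen}$. Choose an integer $M$ such that $\mathcal S_M(G)$ contains all solutions with $\|\psi_0\|_{H^1}\le M_0$. By Lemma 3.1b, for every $\delta>0$,
$$
\lim_{T\to\infty}\ \sup_{\psi\in\mathcal S_M(G)}\ \frac1T\sum_{l=0}^{T-1}\sum_{y\in\mathbb Z}\big(D(\mathsf T_{y,l}\psi)-\delta\big)_+=0.\tag{7.1}
$$

We claim that for each $\epsilon>0$ there is $\delta>0$ such that, for $\psi\in\mathcal S_M(G)$,
$$
\sup_yD(\mathsf T_{y,0}\psi)\le2\delta\quad\Longrightarrow\quad\psi(t)\text{ is $\epsilon$-resolved for }0\le t\le1.\tag{7.2}
$$
Otherwise there are $\psi_k\in\mathcal S_M(G)$ and $t_k\to t_*$ in $[0,1]$ such that $\sup_yD(\mathsf T_{y,0}\psi_k)\to0$, while no $u_k=\psi_k(t_k)$ is $\epsilon$-resolved. By (C), every weak limit of integer translates of $u_k$ has the form $\phi(t_*)$ with $\phi\in\mathrm{Sol}\cap\mathcal S_M(G)$. So it is zero or a soliton profile.

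We now use the profile decomposition of bounded sequences in $H^1(\mathbb R)$ [11]. It provides a subsequence, integers $y_k^j$ with $|y_k^j-y_k^l|\to\infty$ for $j\ne l$, and at most countably many nonzero weak limits $Q^j$ of $u_k(\cdot+y_k^j)$, such that
$$
q_k^J=u_k-\sum_{j\le J}Q^j(\cdot-y_k^j)\qquad\text{satisfies}\qquad\lim_{J\to\infty}\limsup_{k\to\infty}\|q_k^J\|_{L^\infty}=0 .
$$
Fix $J$ so that this upper limit is less than $\epsilon$. The other two terms of (1.2) tend to zero as $k\to\infty$, by the separation of the centers and weak convergence. Thus $u_k$ is $\epsilon$-resolved for large $k$, a contradiction. This proves (7.2).

By (7.1), (7.2) and Chebyshev's inequality, the proportion of times in $[0,T]$ at which $\psi(t)$ is not $\epsilon$-resolved tends to zero, uniformly on $\mathcal S_M(G)$. Since $\mathcal S_M(G)$ is invariant under all time translations, the first assertion follows.

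For the second, apply the first with $\epsilon=2^{-k}$ to obtain $T_k$. Enlarge these so that $T_{k+1}\ge(k+1)T_k$. Let $\mathcal T$ consist of those $t\in[T_k,T_{k+1})$, $k\ge1$, at which $\psi(t)$ is $2^{-k}$-resolved. For $T\in[T_k,T_{k+1})$, every excluded time in $[T_1,T]$ fails to be $2^{-k}$-resolved. Hence $|[0,T]\setminus\mathcal T|\le T_1+2^{-k}T$, and $\mathcal T$ has density one. ∎

## Appendix A. Smoothness of potentials without high frequency reflection

*Proof of Lemma 2.2.* For real $\lambda$ with $|\lambda|>2R$, and $0<a<\frac12$, the disc $\Delta_a=\{|z-\lambda|\le a|\lambda|\}$ lies in $\mathcal D_R$. Let $g(x,z)$ be holomorphic in $z$. We write $g=O_\sigma(c_\lambda)$ if
$$
\sup_{z\in\Delta_a}\|\varphi g(\cdot,z)\|_{H^\sigma}\le Cc_\lambda
$$
for every $a<\frac12$ and every $\varphi\in C_c^\infty(-2,2)$, with $C$ depending only on $a,\varphi,\sigma,R,n$. If $g$ has fixed compact support in $x$, the mean value inequality on a larger disc then gives
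$$
\int\langle k\rangle^{2\sigma}\sup_{z\in\Delta_a}|\hat g(k,z)|^2dk\le Cc_\lambda^2.\tag{A.1}
$$

By (2.2),
$$
i(k+2z)\widehat{\varphi\chi_1}(k,z)=\hat g(k,z),\qquad g=\varphi\psi\chi_2+\varphi'\chi_1.\tag{A.2}
$$
Given $a<a'$ and $k$, choose a circle centered at $\lambda$, between $\partial\Delta_a$ and $\partial\Delta_{a'}$, whose distance from $-k/2$ is at least $(a'-a)|\lambda|/3$. The maximum principle on this circle gives
$$
\sup_{\Delta_a}|\widehat{\varphi\chi_1}(k,\cdot)|\le\frac{C}{|\lambda|+|k|}\sup_{\Delta_{a'}}|\hat g(k,\cdot)|.\tag{A.3}
$$
Since $\chi=O_0(1)$, (A.1) and (A.3) give $\chi_1=O_1(1)$. The second equation of (2.2) gives $\chi_2=O_1(1)$.

Suppose inductively that $\sigma\ge1$, that $\psi$ is bounded in $H^\sigma_{\rm loc}(-2,2)$, and that $\chi=O_\sigma(1)$. As $H^\sigma$ is an algebra, $g=O_\sigma(1)$. By (A.3),
$$
\chi_1=O_\sigma(|\lambda|^{-1})\qquad\text{and}\qquad\chi_1=O_{\sigma+1}(1).
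$$
The second equation of (2.2) gives
$$
\chi_2=\chi_2(0,z)+O_{\sigma+1}(|\lambda|^{-1}).
$$
In particular $\chi=O_{\sigma+1}(1)$, and
$$
g=\chi_2(0,z)\varphi\psi+\tilde g,\qquad\tilde g=O_\sigma(|\lambda|^{-1}).
$$
For real $z\in\Delta_{1/4}$ and large $|\lambda|$ we have $|\chi_2(0,z)|\ge\frac12$, because $|\chi|=1$ and $|\chi_1(0,z)|\le C/|\lambda|$. By (A.2), $\hat g(k,-k/2)=0$. Hence (A.1), applied to $\tilde g$, yields
$$
\int_{|k+2\lambda|\le|\lambda|/2}\langle k\rangle^{2\sigma}|\widehat{\varphi\psi}(k)|^2dk\le C\lambda^{-2}.
$$
Multiply by $|\lambda|$ and sum over $\lambda=\pm(3/2)^j$ with $j$ large. This bounds $\varphi\psi$ in $H^{\sigma+1/2}$ and closes the induction. ∎

## Appendix B. Details of the unique continuation argument

*Proof of Lemma 6.1.* We may assume that $V=0$ on $[-h,h]^2$. By symmetry it suffices to show that $V(x,0)=0$ for $0<x<\ell$, with $\ell$ arbitrary. Put
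$$
y=\ell+2-ct^2-x,\qquad\phi=y^2/2,
$$
where $c$ is so large that the compact set $\mathcal K=\{x\ge0,\ y\ge1\}$ lies in $|t|<h$.

We have $e^{\lambda\phi}Pe^{-\lambda\phi}=S+A$, with symmetric and antisymmetric parts
$$
S=P+\tfrac12\lambda^2\phi_x^2,\qquad A=-\lambda\big(\phi_x\partial_x+\tfrac12+i\phi_t\big).
$$
Their commutator is
$$
[S,A]=-\lambda\partial_x^2-2i\lambda\phi_{xt}\partial_x+\lambda\phi_{tt}+\lambda^3y^2 .
$$
For smooth $g$ supported in $\mathcal K$ and large $\lambda$, it follows that
$$
\|(S+A)g\|_2^2\ge\langle[S,A]g,g\rangle\ge\tfrac12\lambda^3\|g\|_2^2.
$$
Take $g=e^{\lambda\phi}\zeta(y)\mathbf 1_{x>0}V$, where $\zeta$ is smooth, equal to zero for $y\le1$ and to one for $y\ge2$. The term containing $PV$ is absorbed for large $\lambda$. The commutator with $\zeta$ is supported where $\phi\le2$. Thus $\|g\|_2\le Ce^{2\lambda}$. Letting $\lambda\to\infty$ shows that $V=0$ on $\{x>0,\ y>2\}$, which contains $(0,\ell)\times\{0\}$. ∎
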